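\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}
\title{Multiplicities in families of Jacobians and Teichm\"uller curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

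\begin{abstract}
Consider a family of curves of genus $g$ over a curve of genus $b$ with $s$ punctures. We show that an irreducible local system of rank $n$ with infinite monodromy occurs at most $22\,n\sqrt{g(2b+s)}$ times in the first cohomology of the fibers.

The proof is a Castelnuovo--de Franchis argument with coefficients. It plays the log-concavity of the volumes of Betti forms against the size of a twisted cohomology group.

As an application, the genus of a non-isotrivial family whose Jacobian is built from powers of a few small abelian schemes is bounded linearly in $2b+s$. We also obtain restrictions on the Hodge bundle of every Teichm\"uller curve in terms of its area.
\end{abstract}
\maketitle

\section*{Introduction}

The variation of Hodge structures (VHS) of a Shimura curve is made of a single piece of rank two, tensored with a unitary local system, and of a unitary remainder (\cite{VZ04}). The VHS of a Teichm\"uller curve generated by an abelian differential contains the uniformizing local system $\LL$, its Galois conjugates and a complement $\MM$ (\cite{Mo06}). M\"oller (\cite{Mo11}) and, in genus five, Aulicino and Norton (\cite{AN20}) proved that exactly two curves in genus $g\geq 2$ are of both kinds. Recently Chen (\cite{Ch26}) proved the Coleman--Oort conjecture for $g\geq 1000$: no Shimura curve then lies generically in the Torelli locus.

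These theorems say that the cohomology of a family of curves cannot be too repetitive, provided that the repeated piece has rank two and uniformizes a Shimura curve. Here we drop both provisos. We ask how often an \emph{arbitrary} local system can be repeated in an \emph{arbitrary} family. There are three reasons for asking.

First, little is known in general about the complement $\MM$. Beyond th case of a unitary $\MM$ treated in \cite{Mo11}, the most degenerate possibility is that $\MM$ consists mostly of copies of one small local system.

Second, a non-isotrivial semistable family over $\PP^1$ has at least five singular fibers if $g\geq2$ (\cite{Be81}, \cite{Ta95}). One expects many more if the Jacobian is very special.Third, Ekedahl and Serre (\cite{ES93}) asked how far the Jacobian of a curve of large genus can decompose. Repeated factors are one way of decomposing.

Let $C$ be a smooth complex algebraic curve of genus $b$ with $s$ punctures, and put
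$$ e = e(C) = 2b+s. $$
By a \emph{family of curves} we mean a smooth projective morphism $f:X\to C$ with connected fibers of genus $g\geq 2$. Thus $s$ counts all the singular fibers. Our main result is:

\medskip
\noindent{\bf Theorem~\ref{Main}.} {\em Let $\WW$ be an irreducible complex local system of rank $n$ on $C$ with infinite monodromy. For every family of curves $f:X\to C$ of genus $g$, the multiplicity of $\WW$ in $R^1f_*\CC$ is at most}
$$ 22\,n\,\sqrt{g\,e}. $$

The trivial bound is $2g/n$. The hypothesis on the monodromy is necessary, see Remark~\ref{example}. In Section~\ref{sec:appl} we deduce the following statements, in which isogenies and endomorphisms are defined over $C$.
\begin{itemize}
\item A non-isotrivial abelian scheme of any dimension occurs at most $7g^{3/4}e^{1/4}$ times in the Jacobian.
\item The endomorphism ring of the Jacobian modulo its isotrivial part has rank at most $44g^{3/2}e^{1/2}$.
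\item Suppose that $f$ is not isotrivial and that its Jacobian is isogenous to $A_0\times A_1^{k_1}\times\dots\times A_r^{k_r}$ with $A_0$ isotrivial. Then $g\leq 70000\,(\sum_{i\geq1}\dim A_i)^4\,e$.
\item On Teichm\"uller curves of bounded area, the algebra spanned by the monodromy of the Hodge bundle has dimension at least a constant times $\sqrt g$.
\end{itemize}
The third statement is of Coleman--Oort type, but it requires neither an Arakelov equality nor any other condition on the period maps of the $A_i$.

We should say what is not proved here. We do not lower Chen's threshold to the conjectured $g\geq 8$. Our bounds depend on $e$, so they do not imply his theorem, which is uniform in the base. We do not know whether this dependence can be removed, nor whether the exponent $1/2$ is optimal. We have not optimized the constants.

We know two close earlier results. Over a fixed finite field, Serre (\cite{Se97}) showed that a fixed abelian variety occurs only $o(g)$ times in a Jacobian of dimension $g$. Kukulies (\cite{Ku10}) used reduction to finite fields to exclude a given rational Shimura curve with strictly maximal Higgs field from the Torelli locus in large genus. Over $\CC$, Chen (\cite{Ch26}, Theorem~4.1) bounds by four the rank of the moving part of the Hodge bundle of a Shimura curve whose lift to the moduli space of curves is unramified.

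Like Chen, we differentiate the Abel map in Betti coordinates and study the square of the resulting form in cohomology with coefficients. On an unramified Shimura curve Hodge theory forces the relevant class to be vertical, and this is what he exploits. For a general local system there is no such vanishing. We use only that the class lies in a space of dimension $O(n^2ge)$, while it is parametrized by a space of dimension $m^2$, where $m$ is the multiplicity. To compare the two numbers we adapt two ideas from combinatorics. One is Gurvits' operator scaling (\cite{Gu04}). The other is the argument by which Anari, Oveis Gharan and Vinzant (\cite{AOV21}) bound the entropy of a log-concave distribution from below using Jensen's inequality.

\section{Betti forms}\label{sec:betti}

\subsection{Multiplicity spaces}\label{mult}
Let $\VV$ be the local system on $C$ with fibers $H_1(X_c,\CC)$. It is isomorphic to $R^1f_*\CC$ by Poincar\'e duality. We write $\VV=\VV^+\oplus\VV^-$ for its Hodge decomposition. Here $\VV^-=F^0\VV$ is the holomorphic subbundle for which $\VV/\VV^-$ is the Lie algebra of the relative Jacobian $J\to C$.

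By \cite{De87}, Proposition~1.13, there is a decomposition of complex VHS
$$\VV=\bigoplus_i \WW_i\otimes M_i.$$
The $\WW_i$ are polarized complex VHS whose underlying local systems are irreducible and pairwise non-isomorphic. The $M_i$ are constant complex Hodge structures.

\emph{In Sections~\ref{sec:betti} and~\ref{sec:degen} we fix one of the $\WW_i$, call it $\WW$, and suppose that it is not unitary.} Then $\WW$ has more than one Hodge type, so the corresponding $M_i$ has only one. After renumbering the types, $\WW=\WW^+\oplus\WW^-$ with both summands non-zero, and every element of
$$T:=\Hom(\VV,\WW)$$
maps $\VV^\pm$ to $\WW^\pm$. The multiplicity of $\WW$ is $m=\dim T$. The polarization is a flat hermitian form $\langle\ ,\ \rangle$ on $\WW$ for which $\WW^+$ and $\WW^-$ are orthogonal. We choose its sign so that it is positive on $\WW^+$ and negative on $\WW^-$.

\subsection{The derivative of the Abel map}
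Consider the morphism $X\to J$ given on each fiber by $x\mapsto(2g-2)x-K$. Locally it lifts to a smooth real section $\beta$ of $f^*\VV$, unique up to a flat section. Hence
$$\eta:=\nabla\beta$$
is a global closed real $1$-form on $X$ with values in $\VV$. Its restriction to a fiber is harmonic and represents $2g-2$ times the identity of $H_1(X_c,\CC)$.

Since $\beta$ is holomorphic modulo $\VV^-$, the $(0,1)$-part of $\eta$ takes values in $\VV^-$. By conjugation the $(1,0)$-part takes values in $\VV^+$. For $t\in T$ we thus obtain a closed form
$$\eta_t:=t(\eta)=a_t+b_t,\qquad a_t\in A^{1,0}(X,\WW^+),\quad b_t\in A^{0,1}(X,\WW^-).$$
We extend the polarization to forms by $\langle\alpha\otimes w,\alpha'\otimes w'\rangle=\langle w,w'\rangle\,\alpha\wedge\ol{\alpha'}$. For a hermitian tensor $h=\sum h_{kl}\,t_k\otimes\ol{t_l}\in T\otimes\ol T$ we define the \emph{Betti form}
$$\Theta_h:=i\sum_{k,l}h_{kl}\,\langle\eta_{t_k},\eta_{t_l}\rangle .$$
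It is a closed real $(1,1)$-form on $X$. We write $\Theta_t$ if $h=t\otimes\ol t$. In unitary frames of $\WW^+$ and $\WW^-$ we have
\begin{equation}\label{eq:pos}
\Theta_t=i\sum_\mu a_t^\mu\wedge\ol{a_t^\mu}+i\sum_\nu\ol{b_t^\nu}\wedge b_t^\nu .
\end{equation}
Hence $\Theta_h\geq0$ whenever $h\geq0$.

The next lemma is the only place where we use that the Hodge structure of $\WW$ really varies.

\begin{Lemma}\label{nopencil}
If $t,t'\in T$ are linearly independent, then $\Theta_t\wedge\Theta_{t'}$ is not identically zero.
\end{Lemma}

\begin{proof}
The subbundle $\WW^-$ is holomorphic. It is not flat, because $\WW$ is irreducible. So there are a point $c\in C$, a coordinate $z$ near $c$ and a local holomorphic section $\lambda$ of $\WW^\vee$ annihilating $\WW^-$, such that $\lambda':=\nabla_{\partial_z}\lambda$ does not annihilate $\WW^-_c$. On the fiber $X_c$ put
$$\varphi_t=\lambda(a_t),\qquad \psi_t=\lambda'(b_t),$$
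and similarly for $t'$. The forms $\varphi$ are holomorphic and the forms $\psi$ are antiholomorphic.

By Schur's lemma $(t,t'):\VV\to\WW\oplus\WW$ is surjective. The classes of $\varphi_t$ and $\varphi_{t'}$ are non-zero multiples of $\lambda\circ t$ and $\lambda\circ t'$, so these two forms are linearly independent. Moreover $\psi_t\neq0$, since $t$ maps $\VV^-$ onto $\WW^-$.

Suppose that $\Theta_t\wedge\Theta_{t'}=0$. Take coordinates $(z,x)$ near a point of $X_c$ where $\varphi_t$ and $\varphi_{t'}$ do not vanish. There the semipositive forms $\Theta_t$ and $\Theta_{t'}$ have rank one and a common kernel, which is transverse to the fibers. Let $\xi=\partial_z+\kappa\,\partial_x$ span this kernel. By \eqref{eq:pos} we have $\eta_t(\xi)=0$. The function $u=\lambda(t\beta)$ is holomorphic, and therefore
$$\partial_zu+\kappa\,\partial_xu=\lambda'(t\beta).$$
Applying $\partial_{\bar x}$ gives $(\partial_{\bar x}\kappa)\,\varphi_t(\partial_x)=\psi_t(\partial_{\bar x})$ on $X_c$. The same equation holds for $t'$. So $\varphi_{t'}/\varphi_t=\psi_{t'}/\psi_t$ on an open subset of $X_c$. This function is both meromorphic and antimeromorphic, hence constant, a contradiction.
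\end{proof}

\section{Degeneration}\label{sec:degen}

We need to integrate Betti forms over $X$ and to apply Stokes' theorem. For both purposes we compactify $X$ in such a way that $\eta$ stays smooth.

Let $C'\to C$ be the finite \'etale Galois covering that trivializes the $3$-torsion of $J$, and let $X'=X\times_CC'$. The monodromy around the punctures of $C'$ is unipotent. Hence $X'$ has a stable model over the completion $\ol{C'}$ (\cite{DM69}). The minimal resolution of the stable model is a semistable model with smooth total space.

\subsection{A compactification with corners}

\begin{Prop}\label{corners}
Let $\cX\to\ol{C'}$ be either of these two models. There is a compact manifold with corners $\widehat X$ with interior $X'$ such that the inclusion $X'\to\cX$ and the form $\eta$ extend smoothly to $\widehat X$. Over each puncture its boundary has the following faces, where $\theta\in\RR/\ZZ$ is the angle around the puncture.
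\begin{itemize}
\item[i)] For each component of the fiber there is a face $\Sigma\times\RR/\ZZ$. Here $\Sigma$ is the normalized component, with the preimages of the nodes replaced by boundary circles. In a flat frame, the restriction of $\eta$ to this face is pulled back from $\Sigma$.
\item[ii)] For each node there is a face $[0,k]\times(\RR/\ZZ)^2$ with coordinates $(\varrho,\phi,\theta)$. In a flat frame, the restriction of $\eta$ to this face is $v_1\,d\varrho+v_2\,d(\phi-\theta\varrho)$ with constant vectors $v_1,v_2$.
\end{itemize}
\end{Prop}

\begin{proof}
Let $q=\exp 2\pi i(\theta+iY)$ be a coordinate at the puncture. Near a smooth point of the fiber, with coordinates $(x,q)$ on $\cX$, we use $(x,\theta,1/Y)$ as a chart of $\widehat X$.

Near a node $xx'=q^k$ write $x=\exp2\pi i(\phi+iy)$. In the region $y<\frac23kY$ we use the chart
$$(\phi,\ \theta,\ 1/y,\ \varrho),\qquad \varrho=y/Y,$$
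where the last two coordinates are allowed to vanish. On the other side of the node we use the analogous chart for $x'$. On the overlap
$$\phi'=k\theta-\phi,\qquad \varrho'=k-\varrho,\qquad \frac1{y'}=\frac1y\cdot\frac{\varrho}{k-\varrho}.$$
Moreover $1/Y=\varrho\cdot(1/y)$, and $x,x',q$ are smooth functions in these charts. So the charts define a manifold with corners which maps smoothly to $\cX$. In the chart above, $\varrho=0$ is the face of type i) and $1/y=0$ is the face of type ii).

We now use the standard description of periods near a nodal curve (see \cite{Fa73}, Chapter~III). Choose a symplectic basis of homology whose first $a$-cycles span the same rational subspace as the vanishing cycles. The normalized differentials $\omega=(\omega_1,\dots,\omega_g)$ extend to sections of the relative dualizing sheaf. The period matrix is
$$\tau=(\theta+iY)B+\tau_0(q),\qquad B=\diag(B_1,0).$$
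Here $B_1$ is real and positive definite, $\tau_0$ is holomorphic, and the lower right block $B_2$ of $\im\tau_0(0)$ is positive definite.

Near a node, $\omega$ has a primitive along the fibers of the form $(\phi+iy)\,r+F$. The function $F$ is holomorphic in $(x,x',q)$. The constant vector $r$ is the period of $\omega$ over the vanishing cycle, and it lies in $B\RR^g$. In particular, a path that crosses the neck contributes $\pm k(\theta+iY)r$ to the integral of $\omega$, up to a holomorphic function.

Near the fiber, write the relative dualizing sheaf as a difference of two relatively very ample line bundles. Choosing general members, we represent it by an integral combination of sections through smooth points. Summing the integrals of $\omega$ from these sections, we find in each chart a lift of the Abel map of the form
$$\zeta=(\theta+iY)\,c+(\phi+iy)\,r+\zeta_0 .$$
Here $\zeta_0$ is holomorphic on $\cX$, the vectors $c=Bc'$ and $r=Br'$ are real and constant, and $r=r'=0$ away from the nodes.

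The coordinates of $\beta$ in the flat frame are the real vectors $\beta_1,\beta_2$ with $\zeta=\beta_1+\tau\beta_2$. With $w=c'+\varrho r'$ we obtain
\begin{align*}
\beta_2&=w+(\im\tau)^{-1}\big(\im\zeta_0-(\im\tau_0)\,w\big),\\
\beta_1&=\theta\,(c-B\beta_2)+\phi\,r+\re\zeta_0-(\re\tau_0)\,\beta_2 .
\end{align*}
By block inversion $(\im\tau)^{-1}$ is a smooth function of $1/Y$ and $q$, with value $\diag(0,B_2^{-1})$ on the boundary. Hence $\beta$ is smooth in each chart, and $B\beta_2=c+\varrho r$ on the boundary.

On a face of type i) we have $\varrho=0$, so $\beta$ does not depend on $\theta$. On a face of type ii) both $\zeta_0$ and $\tau_0$ are constant, so $\beta_2$ and $\beta_1-(\phi-\theta\varrho)r$ are affine functions of $\varrho$. This proves the two assertions.
\end{proof}

\subsection{Volumes of Betti forms}
For hermitian tensors $h,h'$ we put
$$I(h,h')=\int_X\Theta_h\wedge\Theta_{h'}.$$
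These integrals converge by Proposition~\ref{corners}.

\begin{Cor}\label{concave}
The function $h\mapsto\sqrt{I(h,h)}$ is concave on the cone $h\geq0$.
\end{Cor}

\begin{proof}
Apply Proposition~\ref{corners} to the model $\cX$ with smooth total space. A K\"ahler form on $\cX$ pulls back to a smooth form on $\widehat X$. So for $h\geq0$ the form $\Theta_h$ has finite mass on $\cX$. By the Skoda--El Mir theorem (\cite{Dem}, Chapter~III, \S2), its extension by zero is a closed positive current.

Darvas, Di Nezza and Lu (\cite{DDL21}) proved that the non-pluripolar products of closed positive $(1,1)$-currents $S_1,S_2$ on a compact K\"ahler surface satisfy
$$\int S_1\wedge S_2\ \geq\ \Big(\int S_1^2\Big)^{1/2}\Big(\int S_2^2\Big)^{1/2}.$$
Our currents are smooth off a divisor, so their non-pluripolar products are the ordinary products on $X'$. Hence $I(h,h')\geq\sqrt{I(h,h)I(h',h')}$ for $h,h'\geq0$. The homogeneous function $\sqrt{I(h,h)}$ is therefore superadditive, and so it is concave.
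\end{proof}

\subsection{The square of $\eta$}
For $\sigma=\sum\sigma_{kl}\,t_k\otimes t_l\in T\otimes T$ consider the closed form
$$\Omega_\sigma=\sum_{k,l}\sigma_{kl}\,\eta_{t_k}\wedge\eta_{t_l}\in A^2(X,\WW\otimes\WW).$$
We equip $\WW\otimes\WW$ with the tensor square of the polarization.

\begin{Prop}\label{null}
There is a subspace $N\subset T\otimes T$ of codimension at most $7n^2ge$ such that $\int_X\langle\Omega_\sigma,\Omega_\sigma\rangle=0$ for all $\sigma\in N$.
\end{Prop}

\begin{proof}
This time we apply Proposition~\ref{corners} to the stable model. Over each puncture of $C$ we choose charts at one puncture of $C'$ and transport them to the others by deck transformations. Let $N$ be the space of those $\sigma$ for which the following conditions hold.
\begin{itemize}
\item[(a)] The class of $\Omega_\sigma$ in $H^2(X,\WW\otimes\WW)$ is zero.
\item[(b)] On each face of type i), where $\Omega_\sigma$ is the pullback of a form $\Omega_0$ on $\Sigma$, we have $\int_\Sigma\Omega_0=0$.
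\item[(c)] The restriction of $\Omega_\sigma$ to each face of type ii) is zero.
\end{itemize}

We count these conditions. The group $\pi_1(C)$ can be generated by $e$ elements, so
$$h^1(C,\WW\otimes\WW\otimes R^1f_*\CC)\leq2gn^2e.$$
By Schur's lemma and duality, $H^0$ and $H^2$ of $\WW\otimes\WW$ on $C$ have dimension at most one. By the Leray spectral sequence, (a) thus imposes at most $2gn^2e+2$ linear conditions.

Each face imposes at most $n^2$ conditions. For (c) this is because the restriction of $\Omega_\sigma$ equals
$$\sigma(v_1\otimes v_2-v_2\otimes v_1)\,d\varrho\wedge d(\phi-\theta\varrho).$$
A stable curve has at most $2g-2$ components and $3g-3$ nodes. Since $\Omega_\sigma$ comes from $X$, all the punctures of $C'$ over a given puncture of $C$ impose the same conditions. Finally $e\geq1$, because $\WW$ is not unitary. The codimension of $N$ is therefore at most
$$2gn^2e+2+(5g-5)n^2s\ \leq\ 7n^2ge.$$

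Now let $\sigma\in N$ and $\Omega=\Omega_\sigma$. The inclusion $X'\to\widehat X$ is a homotopy equivalence, so $\Omega=\nabla\gamma$ for a smooth form $\gamma$ on $\widehat X$. By Stokes' theorem $\int_{X'}\langle\Omega,\Omega\rangle$ is the sum of the integrals of $\langle\gamma,\Omega\rangle$ over the faces. The faces of type ii) contribute zero by (c).

Consider a face of type i). The values of $\Omega_0$ are fixed by the monodromy around the puncture, because $\Omega$ is single-valued and independent of $\theta$ in a flat frame. By (b) we can write $\Omega_0=d\gamma_0$, where $\gamma_0$ also has invariant values and restricts to zero on $\partial\Sigma$. We pull $\gamma_0$ back to the face. The $3$-form $\langle\Omega,\gamma_0\rangle$ comes from a surface and so vanishes. Hence
$$\langle\gamma,\Omega\rangle=-d\langle\gamma,\gamma_0\rangle .$$
The integral of this form over the face is zero, by the boundary condition on $\gamma_0$.
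\end{proof}

\section{The bound on multiplicities}\label{sec:main}

This section is devoted to the proof of the main result.

\begin{Thm}\label{Main}
Let $\WW$ be an irreducible complex local system of rank $n$ on $C$ with infinite monodromy. For every family of curves $f:X\to C$ of genus $g$, the multiplicity $m$ of $\WW$ in $R^1f_*\CC$ satisfies
$$m\leq22\,n\sqrt{g\,e}.$$
\end{Thm}

\noindent\emph{Strategy of the proof.} We encode the form $I$ by a hermitian operator $R$ of trace one on $T\otimes T$. It is an average of operators $R_x$ of bounded trace norm, one for each point $x$ of the surface. By Proposition~\ref{null} the whole trace of $R$ is carried by a subspace of dimension at most $7n^2ge$.

On the other hand, we choose a balanced metric on $T$ and use Corollary~\ref{concave}. After discarding a small part of $X$, the average of the $R_x$ then has Hilbert--Schmidt norm $O(1/m)$. Such an operator needs a subspace of dimension comparable to $m^2$ to collect a definite amount of trace.

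\subsection{Reduction to the non-unitary case}
We may suppose that $m\geq3$, since $e\geq1$. As $\VV$ is defined over $\QQ$, all conjugates of $\WW$ under ${\rm Aut}(\CC)$ have rank $n$ and multiplicity $m$. The sum of their isotypic components is defined over $\QQ$, so its monodromy preserves a lattice. If all the conjugates were unitary, this monodromy would be bounded and discrete, hence finite.

Replacing $\WW$ by a conjugate, we may therefore suppose that it is not unitary. Then Sections~\ref{sec:betti} and~\ref{sec:degen} apply.

\subsection{A balanced metric}
A hermitian inner product on $T$ identifies hermitian tensors with hermitian matrices. We write $\mathbf 1$ for the identity matrix.

\begin{Lemma}\label{balanced}
There is an inner product on $T$ such that $I(\mathbf 1,h)=\frac1m\tr h$ for all $h$. In particular $I(\mathbf 1,\mathbf 1)=1$.
\end{Lemma}

\begin{proof}
Start with any inner product. By Lemma~\ref{nopencil} and compactness there is $\varepsilon>0$ with $\int_X\Theta_t\wedge\Theta_{t'}\geq\varepsilon$ for all orthonormal pairs $t,t'$.

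Let $h>0$ have determinant one and eigenvalues $\lambda_1\geq\dots\geq\lambda_m$. Then $\lambda_1\lambda_2^{m-1}\geq1$, so
$$I(h,h)\geq2\varepsilon\lambda_1\lambda_2\geq2\varepsilon\,\lambda_1^{(m-2)/(m-1)}.$$
As $m\geq3$, the function $I(h,h)$ attains a positive minimum on the set of such $h$.

Take the inner product for which a minimizer is $\mathbf 1$. Differentiating at the minimum gives $I(\mathbf 1,h)=0$ for all $h$ of trace zero. It remains to rescale the inner product.
\end{proof}

We fix this inner product and an orthonormal basis $t_1,\dots,t_m$ of $T$.

\subsection{The operator $R$}
Let $\mu=\Theta_{\mathbf 1}^2$. This is a probability measure, concentrated on the open set $X^\circ$ where $\Theta_{\mathbf 1}$ is positive definite. At a point outside $X^\circ$ the kernel of $\Theta_{\mathbf 1}$ lies in the kernel of every $\Theta_h$. So all products $\Theta_h\wedge\Theta_{h'}$ vanish there.

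For $x\in X^\circ$ choose a basis of the tangent space which is orthonormal for $\Theta_{\mathbf 1}$. The matrix of $\Theta_h$ in this basis depends linearly on $h$. We write it as
$$\begin{pmatrix}\tr(hP_0)+\tr(hP_3)&\tr(hP_1)-i\tr(hP_2)\\ \tr(hP_1)+i\tr(hP_2)&\tr(hP_0)-\tr(hP_3)\end{pmatrix}$$
with hermitian $m\times m$ matrices $P_j=P_j(x)$. This $2\times2$ matrix is the identity for $h=\mathbf 1$, and it is semipositive for $h\geq0$. Hence
\begin{equation}\label{eq:P}
\tr P_0=1,\qquad \tr P_j=0,\qquad P_0\pm P_j\geq0\qquad(j=1,2,3).
\end{equation}
In particular each of $P_0,\dots,P_3$ has trace norm at most one. Define an operator on $T\otimes T$ by
$$R_x=P_0\otimes P_0-\sum_{j=1}^3P_j\otimes P_j .$$
Polarizing the determinant of a $2\times2$ matrix gives
\begin{equation}\label{eq:Rx}
\Theta_h\wedge\Theta_{h'}=\tr\big((h\otimes h')R_x\big)\,\mu\qquad\text{at }x.
\end{equation}
Both $P_0$ and $R_x$ are independent of the chosen basis and continuous in $x$.

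The operator $R_x$ has trace one and trace norm at most four. Its positive part therefore has trace at most $5/2$, so
\begin{equation}\label{eq:52}
\tr(\Pi R_x)\leq\tfrac52\qquad\text{for every orthogonal projection }\Pi .
\end{equation}
For a measurable set $G\subset X^\circ$ we put $R_G=\int_GR_x\,d\mu$, and we write $R=R_{X^\circ}$.

\begin{Lemma}\label{trace}
There is an orthogonal projection $\Pi$ of $T\otimes T$, of rank at most $7n^2ge$, with $\tr(\Pi R)=1$.
\end{Lemma}

\begin{proof}
Put $\Theta_{kl}=i\langle\eta_{t_k},\eta_{t_l}\rangle$. Interchanging the two middle $1$-forms, and using the complex bilinear extension of \eqref{eq:Rx}, we find
$$\langle\Omega_\sigma,\Omega_\sigma\rangle=\sum\sigma_{kk'}\,\ol{\sigma_{ll'}}\;\Theta_{kl}\wedge\Theta_{k'l'}=(\sigma^*R_x\,\sigma)\,\mu .$$
Hence $\sigma^*R\,\sigma=0$ for $\sigma$ in the space $N$ of Proposition~\ref{null}. Let $\Pi$ be the projection onto $N^\perp$. Then $\tr(\Pi R)=\tr R=1$.
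\end{proof}

\begin{Lemma}\label{HS}
For every $K>1$ there is a measurable set $G\subset X^\circ$ with
$$\mu(X^\circ\smallsetminus G)\leq\frac1K\qquad\text{and}\qquad\tr(R_G^2)\leq\frac{4K}{m^2}.$$
\end{Lemma}

\begin{proof}
By \eqref{eq:P} and \eqref{eq:Rx} we have $I(\mathbf 1,h)=\int\tr(hP_0)\,d\mu$. So Lemma~\ref{balanced} says that
$$\int P_0(x)\,d\mu(x)=\frac1m\,\mathbf 1 .$$
Now regard the semipositive matrix $P_0(x)$, for a fixed $x$, as a hermitian tensor. It has a Betti form on all of $X$, and we put
$$F(x)=\sqrt{I\big(P_0(x),P_0(x)\big)}.$$
Corollary~\ref{concave} and Jensen's inequality give $\int F\,d\mu\leq1/m$. Let $G=\{F\leq K/m\}$. Its complement has measure at most $1/K$.

Write
$$I_G(h,h')=\int_G\Theta_h\wedge\Theta_{h'}=\tr\big((h\otimes h')R_G\big).$$
For $h\geq0$ we have $0\leq I_G(h,h)\leq I(h,h)$. Adding the lower bounds for $h=P_0+P_j$ and $h=P_0-P_j$ gives $-I_G(P_j,P_j)\leq I_G(P_0,P_0)$. For every $x\in X^\circ$ we conclude that
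$$\tr(R_xR_G)=I_G(P_0,P_0)-\sum_{j=1}^3I_G(P_j,P_j)\leq4F(x)^2 .$$
Integrating over $G$, we obtain
$$\tr(R_G^2)\leq4\int_GF^2\,d\mu\leq\frac{4K}{m}\int F\,d\mu\leq\frac{4K}{m^2}.$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Let $\Pi$ be as in Lemma~\ref{trace} and let $p$ be its rank. Let $G$ be as in Lemma~\ref{HS}. We use the Cauchy--Schwarz inequality for $\tr(\Pi R_G)$, and \eqref{eq:52} on the complement of $G$. This gives
$$1=\tr(\Pi R)\leq\sqrt{p\,\tr(R_G^2)}+\frac5{2K}\leq\frac{2\sqrt{pK}}m+\frac5{2K}.$$
With $K=15/2$ we obtain
$$m^2\leq\frac{135}2\,p\leq\frac{945}2\,n^2ge<22^2\,n^2ge .$$
\end{proof}

\begin{Rem}\label{example}{\rm
The theorem fails for the trivial local system. For even $d\geq4$ and $\lambda\in\PP^1\smallsetminus\{0,1,\infty\}$, consider the smooth projective model of
$$y^2=x^d-1,\qquad w^2=x^d-\lambda .$$
This is a family of genus $g=2d-3$ with $e=3$. Every fiber covers the fixed curve $y^2=x^d-1$. So the trivial local system has multiplicity at least $d-2=(g-1)/2$.
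}\end{Rem}

\section{Isogeny factors and Teichm\"uller curves}\label{sec:appl}

We keep the family $f:X\to C$ and its Jacobian $J$. All homomorphisms of abelian schemes are defined over $C$. Recall that an abelian scheme over $C$ is isotrivial if and only if its monodromy is finite.

The sum of the irreducible summands of $\VV$ with finite monodromy is defined over $\QQ$. By the theorem of the fixed part it is the homology of the largest isotrivial abelian subscheme $J_0\subset J$. Let $\WW_1,\dots,\WW_\ell$ be the remaining irreducible summands up to isomorphism. We denote their ranks by $n_i$ and their multiplicities by $m_i$.

\subsection{Repeated factors of the Jacobian}

\begin{Cor}\label{factors}
Let $A\to C$ be a non-isotrivial abelian scheme of relative dimension $d$. If $A^k$ is an isogeny factor of $J$, then
$$k\leq44\,d\sqrt{ge}\qquad\text{and}\qquad k\leq7\,g^{3/4}e^{1/4}.$$
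Moreover, $\End(J/J_0)$ has rank at most $44\,g^{3/2}e^{1/2}$.
\end{Cor}

\begin{proof}
Some $\WW_i$ occurs in the homology of $A$. Then $n_i\leq2d$ and $k\leq m_i$, which gives the first bound. Theorem~\ref{Main} and $\sum n_im_i\leq2g$ give
$$\sum_im_i^2\leq22\sqrt{ge}\,\sum_in_im_i\leq44\,g^{3/2}e^{1/2}.$$
This implies the second bound. It also implies the last assertion, because $\End(J/J_0)\otimes\CC$ embeds in the commutant of the monodromy, which has dimension $\sum m_i^2$.
\end{proof}

For example, suppose that the Jacobian of a family over $\PP^1$ contains $k$ copies of a non-isotrivial elliptic curve. Then the family has at least $k^2/(1936\,g)$ singular fibers. This is linear in $g$ as soon as the copies fill a fixed proportion of the Jacobian.

\begin{Cor}\label{algebra}
Suppose that $f$ is not isotrivial. Then
$$\sum_{i=1}^{\ell}n_i^2\ \geq\ \frac{g-1}{66\sqrt{ge}}.$$
If $J$ is isogenous to $A_0\times A_1^{k_1}\times\dots\times A_r^{k_r}$ with $A_0$ isotrivial, and if $D=\sum_{i\geq1}\dim A_i$, then
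$$g\leq70000\,D^4e.$$
\end{Cor}

\begin{proof}
Xiao (\cite{Xi87}) proved that the fixed part of the Jacobian of a non-isotrivial family has dimension at most $(5g+1)/6$. We apply this after a base change that makes $J_0$ constant. Together with Theorem~\ref{Main} it gives
$$\frac{g-1}3\leq\sum_in_im_i\leq22\sqrt{ge}\,\sum_in_i^2 .$$
This is the first assertion.

In the situation of the second assertion, every $\WW_i$ occurs in the homology of $A_1\times\dots\times A_r$. So $\sum n_i\leq2D$, and hence $(g-1)^2\leq264^2D^4ge$. It follows that $g-2\leq69696\,D^4e$.
\end{proof}

By Burnside's theorem, $\sum n_i^2$ is the dimension of the complex algebra spanned by the monodromy of $J/J_0$.

\subsection{The Hodge bundle of a Teichm\"uller curve}
Consider a Teichm\"uller curve of genus $g$ generated by an abelian or a quadratic differential. Let $\Gamma\subset{\rm PSL}_2(\RR)$ be its Veech group. Let $a$ be the area of $\mathbb H/\Gamma$ for the metric of curvature $-1$, and let $C$ be the complement of the elliptic points in $\mathbb H/\Gamma$.

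Since $C$ is not compact, its fundamental group is free. So the map $\pi_1(C)\to\Gamma$ lifts to the group of affine diffeomorphisms. Any such lift defines a family of curves over $C$, and what follows holds for each of these families.

\begin{Cor}\label{teich}
Every irreducible summand of rank $n$ of $R^1f_*\CC$ with infinite monodromy has multiplicity at most $22\,n\sqrt{g\,(a/\pi+4)}$. The algebra spanned by the monodromy has dimension at least
$$\frac{g-1}{66\sqrt{g\,(a/\pi+4)}}.$$
\end{Cor}

\begin{proof}
In the Gauss--Bonnet formula for $a/2\pi$, each cusp and each elliptic point contributes at least $1/2$. Hence $a/2\pi\geq e/2-2$, that is, $e\leq a/\pi+4$. Now apply Theorem~\ref{Main} and Corollary~\ref{algebra}.
\end{proof}

For an arithmetic Teichm\"uller curve generated by an abelian differential we have $R^1f_*\CC=\LL\oplus\MM$. By \cite{Mo11} and \cite{AN20} the genus is at most four if $\MM$ is unitary. Corollary~\ref{algebra} treats the case where $\MM$ is a sum of a local system with finite monodromy and of arbitrarily many copies of local systems of total rank $\nu$. It bounds the genus by a constant times $(\nu+2)^4(a+1)$.

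\end{document}
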